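\documentclass{amsart}
\usepackage{amssymb}

\newcommand\at[1]{\mathbin{@}{#1}}
\newcommand\aut{\operatorname{Aut}}
\newcommand\stab{\operatorname{Stab}}
\newcommand\sym{\operatorname{Sym}}
\newcommand\hG{\widehat G}
\newcommand\hK{\widehat K}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The Profinite Twins of the Grigorchuk Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  We prove that the first Grigorchuk group is not determined by its
  finite quotients. It shares its profinite completion with continuum
  many just-infinite $2$-groups of intermediate growth, and with
  another group generated by a five-state automaton.

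  Moreover, every countable residually-$2$ group embeds in a
  $3$-generated just-infinite branch group with that same completion.
\end{abstract}
\maketitle

\section{Introduction}
In 1980 Grigorchuk described an infinite $2$-group $\Gamma$, generated
by a five-state automaton and acting on the binary rooted
tree~\cite{Gri80}. It became the first known group of intermediate
growth~\cite{Gri84}. Its finite quotients are well understood:
$\Gamma$ is just-infinite and has the congruence property, so its
profinite completion $\widehat\Gamma$ is its closure in the
automorphism group of the tree~\cite{Gri00}.

Bartholdi and Siegenthaler~\cite{BS10} studied a second automaton
group with this closure, the ``twisted twin'' of $\Gamma$. It lacks the
congruence property, and its finite quotients distinguish it from
$\Gamma$. Let us call \emph{profinite twin} of a group $G$ a finitely
generated, residually finite group $H$ with $\widehat H\simeq\hG$. The
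question remains whether $\Gamma$ is \emph{profinitely rigid}, that is,
isomorphic to all its profinite twins; and, if it is not, which of its
properties they must share. We prove the following:
\begin{itemize}
\item every countable residually-$2$ group embeds in a profinite twin
  of $\Gamma$, which may be taken $3$-generated, just-infinite and
  branch, see Theorem~\ref{thm:embed}. This describes exactly the
  subgroups of profinite twins of $\Gamma$. In particular some twins
  contain non-Abelian free groups, so the finite quotients of $\Gamma$
  force neither torsion, nor amenability, nor subexponential growth;
\item $\Gamma$ has continuum many pairwise non-isomorphic profinite
  twins which are, like itself, $3$-generated just-infinite $2$-groups
  of intermediate growth, see Theorem~\ref{thm:torsion};
\item some profinite twin of $\Gamma$, not isomorphic to $\Gamma$, is
  generated by a five-state automaton over a larger alphabet, see
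  Theorem~\ref{thm:automaton}.
\end{itemize}
Theorems~\ref{thm:embed} and~\ref{thm:torsion} apply to every
level-transitive, recurrent, regular branch $p$-group generated by a
bounded automaton. None of these groups is therefore profinitely
rigid. They include the twisted twin and the Gupta--Sidki groups;
see~\cite{BS10,BGS03}.

We refer to~\cite{KK25} for a survey of profinite rigidity.
Uncountable families of groups with a common profinite completion were
constructed by Pyber~\cite{Pyb04} and by Nekrashevych~\cite{Nek14}.
Nekrashevych's groups act on the binary tree and, like ours, come from
a wreath recursion that varies with the level. Kionke and Schesler,
building on a method of Segal~\cite{Seg01}, used branch groups to show
that amenability is not a profinite invariant~\cite{KS23}, and embedded
every finitely generated residually finite group in a finitely
generated branch group~\cite{KS24}. In these works the groups are
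designed for the purpose, whereas here the completion is given in
advance. To our knowledge, no profinite twin of $\Gamma$ other than
$\Gamma$ was known.

The usual way of inserting a group $L$ in a branch group is to let it
act along a ray of the tree. The germs at that ray then produce new
Abelian quotients, unless $L$ is perfect; germs have the same effect in
the twisted twin. Since a pro-$p$ group has no non-trivial perfect
subgroup, another idea is needed. We add no generator. Instead we
\emph{deform} the given generators, deep in the tree, while preserving
any prescribed finite set of relations. The deformed generators produce
the derived subgroup of an auxiliary group, which we are free to choose.
The auxiliary group is in turn produced by a deeper deformation, and so
on.

The room for these deformations comes from the largeness of the
finitely presented covers of $\Gamma$, for which see~\cite{BGH13};
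Section~\ref{sec:flexible} proves the relative version that we need.
Other deformations of generating sets of $\Gamma$ appear
in~\cite{BE15}. None of our proofs requires a computer.

\section{Basic Definitions and Notation}\label{sec:basic}
Groups act on the right, $g^h=h^{-1}gh$, $[g,h]=g^{-1}g^h$, and $A'$ is
the derived subgroup of $A$. We fix a prime $p$;
\emph{residually-$p$} means residually a finite $p$-group. Free
products are written $\amalg$, and $C_r=\langle c_1,\dots,c_r\mid
c_1^p,\dots,c_r^p\rangle$ is the free product of $r$ groups of order
$p$. It is residually-$p$~\cite{Gru57}.

Let $X$ be a finite alphabet with at least two letters, $X^*$ the tree
of words over $X$, and $X^\omega$ its boundary. For a group $W$, the
coordinates of $g\in W\wr\sym(X^n)$ are called its \emph{states} and
are written $g\at v$, so that $(gh)\at v=(g\at v)(h\at{v^g})$. For
$w\in W$ we let $v*w$ be the element of the base group with state $w$
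at $v$ and trivial states elsewhere. For $A\le W$ we put
$X^n*A=\prod_{v\in X^n}v*A$. This notation applies to $\aut X^*$
through the wreath decomposition $\psi_n\colon\aut X^*\to\aut
X^*\wr\sym(X^n)$.

A group $G\le\aut X^*$ is \emph{self-similar} if it contains the states
of its elements, \emph{level-transitive} if it is transitive on every
$X^n$, and \emph{recurrent} if $\stab_G(v)\at v=G$ for every vertex $v$.
It is \emph{regular branch} if it has a subgroup $K$ of finite index
with $X*K\le K$. A level-transitive group is \emph{branch} if, for
every $n$, its elements supported below a single vertex of $X^n$
generate a subgroup of finite index. It has the \emph{congruence
property} if every subgroup of finite index contains the pointwise
stabilizer of a level.

The next lemma is the standard double commutator argument;
compare~\cite[Theorem~4]{Gri00}.
\begin{lemma}\label{lem:comm}
Let $J\le W\wr\sym(X^n)$ be transitive on $X^n$, and let
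$R\triangleleft J$ act non-trivially on $X^n$. If $v\in X^n$ and $A\le
J\cap(v*W)$, then $A'\le R$.
\end{lemma}
\begin{proof}
By transitivity some $r\in R$ moves $v$. For $x,y\in A$ we have
$[r,x]=(x^{-1})^rx$, and the first factor commutes with $A$. Hence
$[x,y]=[[r,x],y]\in R$.
\end{proof}

\subsection{The Group $G$}
Throughout the paper, \emph{$G$ is a finitely generated, self-similar,
level-transitive, recurrent, regular branch $p$-group}.

The subgroup $K$ may be replaced by its normal core, so we take it
normal. Then $X^m*K$ is normal of finite index in $G$. Subgroups of
finite index in $G$ are finitely generated torsion groups, and so have
finite Abelianization. By Lemma~\ref{lem:comm}, after replacing $K$ by
$K'$ if necessary, we may assume:
\begin{equation}\label{eq:K}
\parbox{0.8\textwidth}{$K\le G'$, and every non-trivial normal subgroup
of $G$ contains $X^m*K$ for all large $m$.}
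\end{equation}
In particular $G$ is just-infinite. The following is well known;
compare~\cite{GHZ00}.

\begin{lemma}\label{lem:finite}
Every finite $p$-group embeds in $K$.
\end{lemma}
\begin{proof}
Take $g\in K$ of order $p$ and a vertex $v$ moved by $g$. For $A\le K$,
the subgroup $\langle v*A,g\rangle$ of $K$ is isomorphic to
$A\wr\langle g\rangle$. So $K$ contains all iterated wreath products of
groups of order $p$, and these contain all finite $p$-groups.
\end{proof}

The profinite completion $\hG$ is a pro-$p$ group. For $N\le G$ of
finite index we identify $\widehat N$ with the closure of $N$ in $\hG$.
Since $\psi_n(G)$ has finite index in $G\wr\sym(X^n)$, the maps $\psi_n$
extend to compatible open embeddings
\[\psi_n\colon\hG\to\hG\wr\sym(X^n),\]
which we treat as inclusions. Thus elements of $\hG$ have states in
$\hG$. The group $\hG$ acts on $X^*$, faithfully if $G$ has the
congruence property. By~\eqref{eq:K} the open normal subgroups
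\[U_m=X^m*\hK\qquad(m\ge0)\]
form a basis of neighbourhoods of the identity, and
$X^n*U_m=U_{n+m}$. A subgroup of $H\le\hG$ is \emph{open in $H$} if it
contains some $H\cap U_m$. We write $\varphi\equiv\pi\bmod U$ if two
homomorphisms to $\hG$ induce the same map to $\hG/U$. As $U_0$ lies in
the Frattini subgroup of $\hG$, a homomorphism congruent modulo $U_0$
to an epimorphism onto $G$ has dense image.

\subsection{Covers}
A \emph{cover} of $G$ is an epimorphism $\pi\colon P\to G$ with $P$
finitely presented. The group $P$ then acts on $X^*$, and the
epimorphism $\stab_P(v)\to G$, $x\mapsto\pi(x)\at v$, is its
\emph{state map} at $v$.

Fix a finite generating set of $G$ and enumerate its relations. Let
$\varepsilon_k\colon G_k\to G$ be the cover defined by the first $k$ of
them. Then $G$ is the direct limit of the $G_k$, and $G\amalg C_r$ is the
direct limit of the $G_k\amalg C_r$. Hence any finitely many equations
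between words that hold in $G\amalg C_r$ also hold in $G_k\amalg C_r$
for all large $k$.

\begin{lemma}\label{lem:covers}
\begin{enumerate}
\item If a word $z$ is non-trivial in $G$ then, for all large $k$, its
  normal closure in $G_k$ contains $\ker\varepsilon_k$.
\item Let $N\triangleleft G$ have finite index. For all large $k$, if
  $\varphi\colon G_k\to\hG$ satisfies
  $\varphi\equiv\varepsilon_k\bmod\widehat{N'}$, then
  $(\varphi(G_k)\cap\widehat N)'$ is open in $\varphi(G_k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim holds because $G/\langle z\rangle^G$ is finite, hence
finitely presented.

For the second, put $N_k=\varepsilon_k^{-1}(N)$. The finitely generated
Abelian groups $N_k/N_k'$ form a chain of epimorphisms with limit
$N/N'$. This chain stabilizes, so $N_k'=\varepsilon_k^{-1}(N')$ for
large $k$. Then $\varphi(G_k)\cap\widehat N=\varphi(N_k)$ has derived
subgroup $\varphi(N_k')=\varphi(G_k)\cap\widehat{N'}$.
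\end{proof}

\section{Flexibility}\label{sec:flexible}
\begin{definition}
The group $G$ is \emph{flexible} if, for every cover $P\to G$, there are
a vertex $v$ and an epimorphism $\stab_P(v)\to G\amalg C_1$ which
becomes the state map at $v$ when $C_1$ is killed.
\end{definition}

An automorphism of $X^*$ is \emph{bounded} if the number of its
non-trivial states on level $n$ is bounded independently of $n$, and
\emph{finitary} if that number is eventually zero. The bounded
automorphisms form a group. A \emph{bounded automaton} is a finite set
of bounded automorphisms that is closed under taking states.

\begin{theorem}\label{thm:flexible}
If $G$ is generated by a bounded automaton, then $G$ is flexible.
\end{theorem}
We assume this hypothesis in the next two lemmas. The first reduces the
problem to free products of finite groups, and the second treats these.

\begin{lemma}\label{lem:free product}
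For every cover $P\to G$ there is a vertex $v$ whose state map factors
as $\stab_P(v)\to E\to G$, where the first map is onto and $E$ is the
free product of finitely many finite subgroups of $G$.
\end{lemma}
\begin{proof}
We first normalize the automaton, as in~\cite{BKN10}. In the diagram of
a bounded automaton with the identity removed, distinct directed cycles
are disjoint and are not joined by a directed path~\cite{Sid00}.
Replace $X$ by $X^e$, where $e$ exceeds the number of states and is
divisible by the lengths of all cycles. The finitary states now belong
to the finite group $A$ of elements of $G$ with trivial first-level
states. Every other first-level state $s$ of a generator lies on a
cycle, so it satisfies $s\at x=s$ for one letter $x$ and $s\at y\in A$
for all $y\ne x$. Since $G$ is recurrent, these elements and $A$
generate $G$.

Such an $s$ maps $x^\omega$ to $(x^s)^\omega$, and changes only finitely
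many letters of any other ray. If $x^s\ne x$, the forward orbit of
$x^\omega$ under $s$ never returns to $x^\omega$, which is impossible in
a torsion group. Hence $s$ belongs to the finite group
\[B_x=\{g\in G: x^g=x,\ g\at x=g,\ g\at y\in A\text{ for all }y\ne x\}.\]
Let $F$ be the free product of $A$ and the $B_x$ for $x\in X$. It maps
onto $G$. The wreath decomposition lifts, factor by factor, to a
homomorphism $F\to F\wr\sym(X)$, with iterates $\tilde\psi_n\colon F\to
F\wr\sym(X^n)$.

Consider $f=s_1\cdots s_l\in F$, with each $s_i$ in a free factor, and
a ray $\xi$. Put $\xi_i=\xi^{s_1\cdots s_{i-1}}$. The state of $s_i$ at
a long prefix of $\xi_i$ is trivial, unless $s_i\in B_x$ and
$\xi_i=x^\omega$, in which case it is $s_i$. All the $\xi_i$ have the
same tail, so the state of $f$ at a long prefix of $\xi$ lies in a
single $B_x$. By compactness of $X^\omega$, for all large $n$ every state
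of $\tilde\psi_n(f)$ lies in a free factor. The factors embed in $G$.
So if $f$ is trivial in $G$, then $\tilde\psi_n(f)=1$ for all large $n$.

Now lift to $F$ the images in $G$ of the generators of $P$. For large
$n$ the map $\tilde\psi_n$ kills the finitely many relators of $P$, and
so defines a homomorphism $P\to F\wr\sym(X^n)$. For $v\in X^n$, the
state map therefore factors through an epimorphism onto a finitely
generated subgroup of $F$. By Kurosh's theorem this subgroup is a free
product of finitely many finite or cyclic groups. We obtain $E$ by
replacing each of them by its image in $G$, which is finite.
\end{proof}

\begin{lemma}\label{lem:free factor}
Let $E=E_1\amalg\dots\amalg E_k$, where the $E_j$ are finite subgroups
that together generate $G$. For large $n$ and $w\in X^n$, the group
$\stab_E(w)$ has a free factor $D$ that maps onto $C_1$ and is killed by
the state map.
\end{lemma}
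\begin{proof}
An infinite torsion group is not a quotient of a finite or infinite
dihedral group, nor of any finite group. Hence
$\delta=\sum_j(1-1/|E_j|)-1$ is positive.

Form the bipartite graph whose vertices are the points of $X^n$ and, for
each $j$, the $E_j$-orbits on $X^n$; each orbit is joined to its points.
By Bass--Serre theory, $\stab_E(w)$ is the free product of the
fundamental group of this graph and of one group for each orbit $O$.
That group is a conjugate of the stabilizer in $E_j$ of a point of $O$.

Call an $E_j$-orbit \emph{passive} if all states of $E_j$ at its points
are trivial. The elements of the $E_j$ are bounded, so the number of
other orbits is bounded independently of $n$. If a passive orbit has a
non-trivial stabilizer, the corresponding free factor is a non-trivial
finite $p$-group killed by the state map, and we take it for $D$.

Otherwise all passive orbits are free. In the subgraph spanned by $X^n$
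and the passive orbits, the number of edges then exceeds the number of
vertices by $\delta|X|^n-O(1)$. For large $n$ this subgraph contains a
simple cycle. Choose a maximal tree of the whole graph containing all
but one edge of the cycle. The remaining edge gives an infinite cyclic
free factor $D$. Its generator is conjugate to the product of the
elements of the $E_j$ read along the cycle, and each of these has trivial
state at the point where it is read. So the state map kills $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flexible}]
Take $v,E,w,D$ from the two lemmas and write $\stab_E(w)=D_0\amalg D$.
The state map sends $D_0$ onto $G$. Combining it with an epimorphism
$D\to C_1$, we get the required composite
$\stab_P(vw)\to\stab_E(w)\to G\amalg C_1$.
\end{proof}

\section{Deformations}
\begin{definition}
A \emph{deformation} of \emph{level} $n$ and \emph{rank} $r$ of a cover
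$\pi\colon P\to G$ is a homomorphism
\[\Psi\colon P\to(G\amalg C_r)\wr\sym(X^n)\]
which becomes $\psi_n\circ\pi$ when $C_r$ is killed, and which satisfies
$\Psi(\stab_P(v))\at v=G\amalg C_r$ for some $v\in X^n$.
\end{definition}

\begin{lemma}\label{lem:exist}
If $G$ is flexible then, for every $r\ge1$, every cover has deformations
of rank $r$ and of arbitrarily large level.
\end{lemma}
\begin{proof}
Let $\stab_P(v_0)\to G\amalg C_1$ be given by flexibility, and let
$|X|^j\ge r$. Map $G\amalg C_1$ to $(G\amalg C_r)\wr\sym(X^j)$, using
$\psi_j$ on $G$ and sending the generator of $C_1$ to
$(c_1,\dots,c_r,1,\dots,1)$. Fix $v_1\in X^j$. The states at $v_1$ of the
stabilizer of $v_1$ include $G$, by recurrence, and a $G$-conjugate of
each $c_i$, by transitivity. With $v=v_0v_1$ we thus obtain an
epimorphism $\theta\colon\stab_P(v)\to G\amalg C_r$ lifting the state
map.

For each $w$ on the level of $v$ choose $t_w\in P$ with $v^{t_w}=w$,
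taking $t_v=1$, and put $g_w=\pi(t_w)\at v$. The formula
$\Psi(x)\at w=g_w^{-1}\,\theta(t_w\,x\,t_{w^x}^{-1})\,g_{w^x}$ defines a
deformation.
\end{proof}

Let $\Psi$ be a deformation. Since $P$ is finitely presented, $\Psi$
lifts to a homomorphism $P\to(G_k\amalg C_r)\wr\sym(X^n)$ for some $k$.
We fix such a lift, and use the induced lifts for all larger $k$.
Suppose given homomorphisms $\varphi\colon G_k\to\hG$ with
$\varphi\equiv\varepsilon_k\bmod U_m$, and $\tau\colon C_r\to U_m$.
Applying them to the states of the lift, we get a homomorphism
$P\to\hG\wr\sym(X^n)$ that agrees with $\psi_n\circ\pi$ modulo
$X^n*U_m$. It therefore takes values in $\hG$. We denote it by
$\Psi[\varphi,\tau]$; it depends continuously on $(\varphi,\tau)$, and
\begin{equation}\label{eq:close}
\Psi[\varphi,\tau]\equiv\pi\bmod U_{n+m}.
\end{equation}

The following proposition is our main tool. What matters is that $m$,
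$u$ and $k$ do not depend on $\varphi$ and $\tau$.

\begin{proposition}\label{prop:image}
For every deformation $\Psi$ of level $n$ and rank $r$ there are
$m\ge1$ and $u\in X^m$ such that the following holds for all large $k$.
If $\varphi\colon G_k\to\hG$ and $\tau\colon C_r\to u*\hK$ are
homomorphisms with $\varphi\equiv\varepsilon_k\bmod U_m$, then the image
of $\Psi[\varphi,\tau]$ contains
\[X^n*\tau(C_r)'\qquad\text{and}\qquad X^n*(\varphi(G_k)\cap U_m).\]
\end{proposition}
\begin{proof}
We first make some choices in $G$. Let $v$ be as in the definition of a
deformation. Take $g_0,g_1\in K$ that do not commute, and $x_0,x_1\in P$
with $\pi(x_i)=v*g_i$. For $w\ne v$, the states $\Psi(x_i)\at w$ lie in
the normal closure of $C_r$. So there is a finite set $Y\subset G$ with
\begin{equation}\label{eq:support}
\Psi(x_i)\at w\in\langle C_r^{\,g}:g\in Y\rangle
\qquad(i=0,1;\ w\in X^n\setminus\{v\}).
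\end{equation}

Fix a ray $\xi$, and a subgroup $N\le K$, normal of finite index in $G$,
with $[g_0,g_1]\notin N$. The orbits of $N$ on $X^\omega$ are infinite.
A group with infinite orbits can move any finite set off
itself~\cite{Neu76}, so there is $h\in N$ with
$\xi^Y\cap\xi^{Yh}=\varnothing$. Choose $y\in P$ with
$\pi(y)=\prod_{w\in X^n}w*h$, and put
\[x=[x_0,x_1^y],\qquad z_0=[g_0,g_1^h].\]
Then $z_0\notin N$, and
\begin{equation}\label{eq:main state}
\Psi(x)\at v\in z_0\,\langle C_r^{\,g}:g\in G\rangle.
\end{equation}
The normal closure of $z_0$ has finite index in $G$, so it is not
Abelian. Choose $f\in G$ with $z=[z_0,z_0^f]\ne1$.

Let $u$ be the prefix of $\xi$ of length $m$, where $m$ is so large that
$u^Y\cap u^{Yh}=\varnothing$, that $z_0$ acts non-trivially on $X^m$, and
that $X^m*K\le\langle z\rangle^G$.

Represent $z_0$, $f$ and the elements of $Y$ by words, and $z$ by the
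word $[z_0,z_0^f]$. For all large $k$, the lift of $\Psi$
satisfies~\eqref{eq:support} and~\eqref{eq:main state} in $G_k\amalg
C_r$, and the states of $\stab_P(v)$ at $v$ make up all of $G_k\amalg
C_r$. Indeed these conditions amount to finitely many equations. By
Lemma~\ref{lem:covers}, the normal closure of $z$ in $G_k$ also contains
$\varepsilon_k^{-1}(X^m*K)$ for all large $k$.

Now let $\varphi$ and $\tau$ be given, and let $H$ be the image of
$\chi=\Psi[\varphi,\tau]$. Put
\[J=\langle\varphi(G_k),\tau(C_r)\rangle,\qquad
T=\langle\tau(C_r)\rangle^J,\qquad R=\{j\in J:v*j\in H\}.\]
We have $H\le J\wr\sym(X^n)$ and $\stab_H(v)\at v=J$. Hence $R$ is normal
in $J$, and $X^n*R\le H$ by transitivity. It remains to prove that $R$
contains $\tau(C_r)'$ and $\varphi(G_k)\cap U_m$.

Let $w\ne v$. By~\eqref{eq:support}, both states $\chi(x_i)\at w$ lie in
$\prod_{t\in u^Y}t*\hK$. The state $\chi(y)\at w$ is congruent to $h$
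modulo $U_m$, so $\chi(x_1^y)\at w$ lies in $\prod_{t\in u^{Yh}}t*\hK$.
These two products commute, and therefore $\chi(x)\at w=1$. This shows
that $\rho=\chi(x)\at v$ belongs to $R$. By~\eqref{eq:main state} we
have $\rho\in\varphi(z_0)T$.

Since $T\le U_m$, the element $\rho$ acts on $X^m$ as $z_0$ does, hence
non-trivially. Each conjugate of $\tau(C_r)$ lies in $t*\hK$ for some
$t\in X^m$, so $T$ is the direct product of the groups $T\cap(t*\hK)$.
Lemma~\ref{lem:comm}, applied to $J$ on level $m$, gives $T'\le R$. In
particular $\tau(C_r)'\le R$.

Finally, $TR/R$ is an Abelian normal subgroup of $J/R$ that contains the
image of $\varphi(z_0)$. So $\varphi(z)\in R$, and $R$ contains
$\varphi(\varepsilon_k^{-1}(X^m*K))=\varphi(G_k)\cap U_m$.
\end{proof}

\section{The Profinite Completion}
We shall recognize profinite twins by the following criterion.

\begin{proposition}\label{prop:tower}
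Let $H_0,H_1,\dots$ be dense subgroups of $\hG$ and let $n_0,n_1,\dots$
be positive integers. Suppose that
\begin{enumerate}
\item for all $i$, the states of $H_i$ on level $n_i$ lie in $H_{i+1}$;
\item for all $i$, there is $m$ with $X^{n_i}*(H_{i+1}\cap U_m)\le H_i$;
\item for infinitely many $i$, the group $(H_i\cap\hK)'$ is open in
  $H_i$.
\end{enumerate}
Then the inclusion of $H_0$ induces an isomorphism
$\widehat{H_0}\to\hG$. If $G$ has the congruence property, then $H_0$ is
a just-infinite branch group.
\end{proposition}
\begin{proof}
Let $g\in\hG$ have all its states on level $n_i$ in $H_{i+1}$, and take
$m$ as in~(2). By density there is $h\in H_i$ with $h^{-1}g\in
U_{n_i+m}$. By~(1) the states of $h^{-1}g$ lie in $H_{i+1}\cap U_m$, so
$g\in H_i$ by~(2). Writing $N_i=n_0+\dots+n_{i-1}$, we deduce by
induction that
\begin{equation}\label{eq:full}
H_0=\{g\in\hG:g\at v\in H_i\text{ for all }v\in X^{N_i}\}.
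\end{equation}
In particular $H_0\cap U_{N_i+m}=X^{N_i}*(H_i\cap U_m)$ for all $m\ge0$.

Let $R\triangleleft H_0$ act non-trivially on the tree. Choose $i$ as
in~(3), so large that $R$ acts non-trivially on $X^{N_i}$. By
Lemma~\ref{lem:comm}, $R$ contains $X^{N_i}*(H_i\cap\hK)'$, and so $R$ is
open in $H_0$.

As $H_0$ is level-transitive, this applies to every normal subgroup of
finite index. Hence $\hG$ induces the full profinite topology on its
dense subgroup $H_0$, which proves the first claim. If $G$ has the
congruence property, then $H_0$ acts faithfully, and the argument
applies to every non-trivial normal subgroup. So $H_0$ is just-infinite.
It is branch because the groups $X^{N_i}*(H_i\cap\hK)$ have finite index
in it.
\end{proof}

\section{Subgroups of Twins}
\begin{theorem}\label{thm:embed}
Suppose that $G$ is flexible and $d$-generated, and let $L$ be a
countable residually-$p$ group. Then $L$ embeds in a $d$-generated
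subgroup $H$ of $\hG$ whose inclusion induces an isomorphism $\widehat
H\to\hG$. If $G$ has the congruence property, then $H$ is a
just-infinite branch group.
\end{theorem}

The group $\Gamma$ satisfies the assumptions of Section~\ref{sec:basic}
with $p=2$, and is generated by a bounded automaton;
see~\cite{BGS03} and Section~\ref{sec:automaton}. Its profinite twins are
countable subgroups of a pro-$2$ group. With Theorem~\ref{thm:flexible}
we obtain:
\begin{corollary}
A group embeds in a profinite twin of $\Gamma$ if and only if it is
countable and residually-$2$.
\end{corollary}

Proposition~\ref{prop:image} only produces derived subgroups of groups
generated by elements of order $p$. The next lemma shows that this is
enough. It uses the wreath product trick of B.~H. and
H.~Neumann~\cite{NN59}.

\begin{lemma}\label{lem:neumann}
Let $S$ be a finite subset of a residually-$p$ group $L$. There are a
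residually-$p$ group $L^+\ge L$, an integer $r\ge1$ and a homomorphism
$\mu\colon C_r\to L^+$ with $S\subseteq\mu(C_r)'$.
\end{lemma}
\begin{proof}
By induction we may assume $S=\{g\}$. Suppose first that $L$ is finite.
Let $E$ be a finite $p$-quotient of $C_2$ in which the image $c$ of
$c_1c_2$ has order at least that of $g$. Embed $L$ in $L^E\rtimes E$ as
the constant functions. Define $f\in L^E$ by $f(tc^i)=g^{-i}$, where $t$
ranges over representatives of the cosets $t\langle c\rangle$. Then
\[g=[f,c]=(c^{-1})^fc.\]
In particular $g$ is a product of four elements of order dividing $p$.
Applying the same construction to $f$, we reach a finite $p$-group in
which $g=[e_1e_2e_3e_4,e_5e_6]$ with all $e_i^p=1$.

In general, embed $L$ in a Cartesian product of finite $p$-groups and
apply this in each coordinate. The same equation then holds in the
product of the enlarged groups.
\end{proof}

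\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Write $L=\{\ell_0,\ell_1,\dots\}$, and put $L_0=L$ and $M_0=1$. By
Lemma~\ref{lem:neumann} there are residually-$p$ groups $L_0\le
L_1\le\cdots$ and, for $i\ge1$, homomorphisms $\mu_i\colon C_{r_i}\to
L_i$ with images $M_i$, such that
\begin{equation}\label{eq:M}
\langle M_i,\ell_i\rangle\le M_{i+1}'\qquad(i\ge0).
\end{equation}
Choose homomorphisms $\lambda_i\colon L_i\to\Lambda_i$ to finite
$p$-groups, with $\lambda_i(\ell_i)\ne1$ whenever $\ell_i\ne1$.

We construct by induction covers $\pi_i\colon P_i\to G$, integers $m_i$
and vertices $u_i\in X^{m_i}$. For $i\ge1$ we also construct
homomorphisms $\iota_i\colon\Lambda_{i-1}\to P_i$ such that $\pi_i\iota_i$
embeds $\Lambda_{i-1}$ in $X^{m_i}*K$. Start with $P_0$ free of rank $d$
and $m_0=0$.

Given the data of index $i$, Lemma~\ref{lem:exist} provides a deformation
$\Psi_i$ of $\pi_i$, of rank $r_{i+1}$ and level $n_i>m_i$. We take $n_i$
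so large that
\begin{equation}\label{eq:n}
X^{n_i}*K\le K'\qquad\text{and, if $i\ge1$,}\qquad
(X^{n_i}*K)\cap\pi_i\iota_i(\Lambda_{i-1})=1.
\end{equation}
Let $m_{i+1}$ and $u_{i+1}$ be given by Proposition~\ref{prop:image} for
$\Psi_i$. Embed $\Lambda_i$ in $X^{m_{i+1}}*K$ by
Lemma~\ref{lem:finite}. Take $(P_{i+1},\pi_{i+1})=(G_k,\varepsilon_k)$,
where $k$ is large enough for Proposition~\ref{prop:image}, for
Lemma~\ref{lem:covers}(2) with $N=K$, and for this embedding to lift to a
homomorphism $\iota_{i+1}$. Choose also two distinct vertices
$v_i,w_i\in X^{n_i}$ below $u_i$.

We now perform all these deformations at once. Let $\Omega_i$ be the set
of pairs of homomorphisms
\[\varphi\colon P_i\to\hG,\qquad\tau\colon L_i\to u_i*\hK,\qquad
\text{with }\varphi\equiv\pi_i\bmod U_{m_i}.\]
It is compact Hausdorff for pointwise convergence, and it contains
$(\pi_i,1)$. Define a continuous map $\Omega_{i+1}\to\Omega_i$,
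$(\varphi_{i+1},\tau_{i+1})\mapsto(\varphi_i,\tau_i)$, by
\begin{align}
\varphi_i&=\Psi_i[\varphi_{i+1},\tau_{i+1}\mu_{i+1}],\label{eq:phi}\\
\tau_i(\ell)&=\bigl(v_i*\tau_{i+1}(\ell)\bigr)\,
\bigl(w_i*\varphi_{i+1}\iota_{i+1}\lambda_i(\ell)\bigr).\label{eq:tau}
\end{align}
Both states in~\eqref{eq:tau} lie in $U_{m_{i+1}}\le\hK$, and the two
factors commute, so $\tau_i$ is a homomorphism to $u_i*\hK$. The inverse
limit of the $\Omega_i$ is non-empty. Fix a point
$(\varphi_i,\tau_i)_{i\ge0}$ in it and put $H_i=\varphi_i(P_i)$. These
groups are dense in $\hG$. We claim that $H=H_0$ is as required.

By~\eqref{eq:close} we have $\varphi_i\equiv\pi_i\bmod U_{n_i}$. So
$\varphi_i\iota_i$ is injective, by~\eqref{eq:n}. If $\ell_i\ne1$, the
second factor in~\eqref{eq:tau} therefore shows that
$\tau_i(\ell_i)\ne1$, and the first then shows that
$\tau_j(\ell_i)\ne1$ for all $j<i$. Thus $\tau_0$ is injective.

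By Proposition~\ref{prop:image},
\begin{equation}\label{eq:contains}
X^{n_i}*\tau_{i+1}(M_{i+1}')\le H_i,\qquad
X^{n_i}*(H_{i+1}\cap U_{m_{i+1}})\le H_i.
\end{equation}
Hence the second factor in~\eqref{eq:tau} always lies in $H_i$. The first
does too if $\ell\in M_{i+1}'$, or if $\tau_{i+1}(\ell)\in H_{i+1}$. The
former case and~\eqref{eq:M} give
\[\tau_i(M_i)\le H_i\quad\text{and}\quad\tau_i(\ell_i)\in H_i
\qquad\text{for all }i.\]
The latter case then gives $\tau_j(\ell_i)\in H_j$ for $j=i-1,\dots,0$. So
$\tau_0$ embeds $L$ in $H_0$.

It remains to check the hypotheses of Proposition~\ref{prop:tower}.
By~\eqref{eq:phi}, the states of $H_i$ on level $n_i$ lie in $\langle
H_{i+1},\tau_{i+1}(M_{i+1})\rangle$, and we have just seen that this
group is $H_{i+1}$. This is~(1). Condition~(2) is part
of~\eqref{eq:contains}. Condition~(3) holds for all $i\ge1$ by
Lemma~\ref{lem:covers}(2), since $U_{n_i}\le\widehat{K'}$.
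\end{proof}

\section{Torsion Twins}
We now construct twins that resemble $G$.

\begin{theorem}\label{thm:torsion}
Suppose that $G$ is flexible and $d$-generated. Then $G$ has continuum
many pairwise non-isomorphic profinite twins that are $d$-generated
just-infinite $p$-groups. If $G$ has subexponential growth, they may all
be taken of intermediate growth.
\end{theorem}

Let $\Phi$ be the free group of rank $d$. The twins will be limits of
generating $d$-tuples of $G$ itself.

\begin{lemma}\label{lem:move}
Let $\pi\colon\Phi\to G$ be onto, let $R\subset\ker\pi$ be finite, and
let $j\ge0$. There is an epimorphism $\pi^+\colon\Phi\to G$ with
$R\subset\ker\pi^+$, $\pi^+\equiv\pi\bmod U_j$ and
$\ker\pi\not\le\ker\pi^+$.
\end{lemma}
\begin{proof}
Let $\Psi$ be a deformation of rank $2$ and level $n\ge j$ of the cover
$P=\Phi/\langle R\rangle^\Phi\to G$. Take $v\in X^n$ and $x\in\stab_P(v)$
with $\Psi(x)\at v=c_1c_2$, and let $q$ be the order of $\pi(x)$. Let
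$m,u,k$ be as in Proposition~\ref{prop:image}. By Lemma~\ref{lem:finite}
there is $\tau\colon C_2\to u*K$ with $\tau(c_1c_2)^q\ne1$.

Put $\pi^+=\Psi[\varepsilon_k,\tau]$. Its values differ from those of
$\pi$ by elements of $X^{n+m}*K$, so they lie in $G$. Its image contains
$X^{n+m}*K$ by Proposition~\ref{prop:image}, so it is all of $G$.
Finally $\pi^+(x^q)\at v\ne1$, while $\pi(x^q)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
To each finite binary word $\sigma$ we attach an epimorphism
$\pi_\sigma\colon\Phi\to G$, a finite set $R_\sigma\subset\ker\pi_\sigma$
and an integer $m_\sigma$. For the empty word they are arbitrary. Given
them for $\sigma$, put $\pi_{\sigma0}=\pi_\sigma$, and let $\pi_{\sigma1}$
be provided by Lemma~\ref{lem:move} for $\pi_\sigma,R_\sigma,m_\sigma$.
Pick $x_\sigma\in\ker\pi_{\sigma0}\setminus\ker\pi_{\sigma1}$. For
$\eta\in\{\sigma0,\sigma1\}$, of length $j$, choose $R_\eta\supseteq
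R_\sigma$ and $m_\eta>m_\sigma$ so large that:
\begin{enumerate}
\item $x_\sigma\in R_{\sigma0}$ and $\pi_{\sigma1}(x_\sigma)\notin
  U_{m_{\sigma1}}$;
\item for each $x\in\Phi$ of length at most $j$, some $x^{p^e}$ lies in
  $R_\eta$;
\item for each such $x$ with $\pi_\eta(x)\ne1$, the normal closure of
  $R_\eta\cup\{x\}$ contains $\pi_\eta^{-1}(X^{m_\eta}*K)$;
\item if $G$ has subexponential growth then, for some $l\ge1$, the ball
  of radius $l$ in $\Phi/\langle R_\eta\rangle^\Phi$ has at most
  $(1+1/j)^l$ elements.
\end{enumerate}
Condition~(3) can be met because of~\eqref{eq:K} and because finite
groups are finitely presented. For~(4), choose $l$ for the generating
tuple $\pi_\eta$ of $G$, and include all its relations of length at most
$2l$.

Along an infinite binary word the $\pi_\sigma$ converge to a homomorphism
$\varphi\colon\Phi\to\hG$. For every prefix $\sigma$, it kills $R_\sigma$
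and is congruent to $\pi_\sigma$ modulo $U_{m_\sigma}$. Its image $H$ is
dense, and is a $p$-group by~(2). If $\varphi(x)\ne1$, then
$\pi_\sigma(x)\ne1$ for all long prefixes $\sigma$, so by~(3) the normal
closure of $\varphi(x)$ is open in $H$. Hence $H$ is just-infinite and
$\widehat H\simeq\hG$.

When~(4) applies, submultiplicativity of growth functions shows that $H$
has subexponential growth. Its growth is not polynomial by Gromov's
theorem~\cite{Gro81}, since it is an infinite torsion group.

By~(1), different infinite words give different kernels $\ker\varphi$. A
countable group has only countably many generating $d$-tuples, so
continuum many isomorphism types occur.
\end{proof}

\section{An Automaton}\label{sec:automaton}
In this section $X=\{0,1\}$ and $G=\Gamma=\langle a,b,c,d\rangle$, where
$a$ changes the first letter of a word and
\[\psi_1(b)=(a,c),\qquad\psi_1(c)=(a,d),\qquad\psi_1(d)=(1,b).\]
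The set $V=\{1,b,c,d\}$ is a Klein four-group. By the congruence
property, $\widehat\Gamma$ is a subgroup of $\aut X^*$, and the usual
branching subgroup $K=\langle[a,b]\rangle^\Gamma$
satisfies~\eqref{eq:K}. We repeat one deformation periodically.

\begin{theorem}\label{thm:automaton}
For some $n$, a five-state automaton over the alphabet $X^n$ generates a
profinite twin of $\Gamma$ that is not isomorphic to $\Gamma$.
\end{theorem}
\begin{proof}
Let $\pi\colon F=\langle a\rangle\amalg V\to\Gamma$ be the natural cover.
The formulas above define homomorphisms $\tilde\psi_M\colon F\to
F\wr\sym(X^M)$. As in the proof of Lemma~\ref{lem:free product}, the
states of $\tilde\psi_M(f)$ lie in $\{1,a,b,c,d\}$ for any given $f\in F$
and all large $M$. Consequently $\tilde\psi_M(f)=1$ for all large $M$ if
$\pi(f)=1$.

Put $\tilde K=\langle[a,b]\rangle^F$. The element $[b^a,d]$ lies in
$\tilde K$ and decomposes as $(1,[a,b])$, and every generator of $F$ is a
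state of an element fixing the first level. By conjugation and induction,
\begin{equation}\label{eq:Ktilde}
X^M*\tilde K\le\tilde\psi_M(\tilde K)\qquad\text{for all }M.
\end{equation}

Write $C_1=\langle t\rangle$, and let $\sigma$ be the transposition of
$00$ and $01$. Define $\Psi$ on $F$ by $\Psi(a)=\psi_2(a)$ and
\[\Psi(b)=(1,1,a,d)\sigma,\qquad\Psi(c)=(t,t,1,b)\sigma,\qquad
\Psi(d)=(t,t,a,c),\]
the states being listed at $00,01,10,11$. The relations of $V$ hold, and
setting $t=1$ gives $\psi_2\circ\pi$. The four vertices are connected by
moves of $\Psi(a)$ and $\Psi(b)$ with trivial states, and each of
$t,a,b,c,d$ occurs as a state at a fixed vertex. So $\Psi$ is a
deformation of level $2$ and rank $1$.

Take $m$ and $u$ from Proposition~\ref{prop:image}. Take $k$ large enough
for that proposition, with the lift of $\Psi$ given by the same formulas,
and for Lemma~\ref{lem:covers}(2) with $N=K$ and with $N=X^m*K$. The
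involution $(ac)^4=\psi_2^{-1}(b,b,b,b)$ lies in $K$; indeed $b$ is
central modulo $K$, and $(ad)^4=1$. Choose $s\in F$ with
$\pi(s)=u*(ac)^4$. Now fix $M\ge m+3$ so large that:
\begin{itemize}
\item $\tilde\psi_M$ kills $s^2$ and the relators of $G_k$;
\item the states of $\tilde\psi_M(s)$ lie in $\{1,a,b,c,d\}$;
\item $X^M*K\le X^m*K'$.
\end{itemize}
Put $n=M+2$.

Let $\Omega$ be the space of homomorphisms $\varphi\colon
F\to\widehat\Gamma$ with $\varphi\equiv\pi\bmod U_0$. For
$\varphi\in\Omega$, apply $\varphi$ to the states of $\tilde\psi_M$ to
obtain $\varphi^\sharp\colon F\to\widehat\Gamma$. Then
$\varphi^\sharp\equiv\pi\bmod U_M$, and $\varphi^\sharp$ defines a
homomorphism on $G_k$. The states of $\tilde\psi_M(s)$ at vertices not
below $u$ are trivial, so $\varphi^\sharp(s)$ lies in $u*\hK$; its square
is trivial. Hence
\[\varphi\mapsto\Psi[\varphi^\sharp,\,t\mapsto\varphi^\sharp(s)]\]
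maps $\Omega$ to itself. It turns congruences modulo $U_j$ into
congruences modulo $U_{j+n}$, so it has a fixed point $\varphi$. Put
$H=\varphi(F)$ and $H^\sharp=\varphi^\sharp(F)$. By construction the set
$\varphi(\{1,a,b,c,d\})$ contains the states of its elements on level
$n$. It is the required automaton.

We apply Proposition~\ref{prop:tower} to the sequence
$H,H^\sharp,H,H^\sharp,\dots$, with levels $2,M,2,M,\dots$.
Condition~(1) holds by construction, and~(3) holds for $H^\sharp$ by
Lemma~\ref{lem:covers}. By Proposition~\ref{prop:image}, $H$ contains
$X^2*W$ with $W=H^\sharp\cap U_m$, which is~(2) for $H$. The normal
subgroup $\varphi(\tilde K)$ of $H$ acts non-trivially on $X^2$, because
$[a,b]$ does. By Lemma~\ref{lem:comm} it contains $X^2*W'$. As $W'$ is
open in $H^\sharp$ by Lemma~\ref{lem:covers}, the group $\varphi(\tilde
K)$ is open in $H$. By~\eqref{eq:Ktilde}, $H^\sharp$ contains
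$X^M*\varphi(\tilde K)$, which is~(2) for $H^\sharp$. Thus $H$ is a branch
group and a profinite twin of $\Gamma$.

To distinguish $H$ from $\Gamma$ we use Rubin's theorem~\cite{Rub89}: an
isomorphism between two locally dense groups of homeomorphisms of the
Cantor set is induced by a homeomorphism. Here \emph{locally dense} means
that, for every open set $O$, each orbit in $O$ of the subgroup supported
in $O$ is somewhere dense. Both $\Gamma$ and $H$ are locally dense on
$X^\omega$. Indeed, by~\eqref{eq:full} in the case of $H$, they contain
dense subgroups of $v*\hK$ for all $v$ on arbitrarily deep levels, and
the orbits of $\hK$ are open.

Call a ray \emph{singular} for $g$ if it lies on the boundary of the
interior of the fixed point set of $g$. An element of $\Gamma$ has a
trivial state along all but finitely many rays, so it has finitely many
singular rays. It suffices to show that $\varphi(d)$ has infinitely many.

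Each of $\varphi(b),\varphi(c),\varphi(d)$ is non-trivial and fixes a
cylinder pointwise, namely that of $110$, $11110$ and $1110$
respectively. Each also fixes $1^n$, and taking the state at $1^n$
permutes them by a power of a $3$-cycle. So $1^\omega$ is singular for
all three. Next, $\varphi(d)$ fixes the vertex
$w=00\,u\,00\,1^{M-m-2}$ of level $n$. By the choice of $s$, its state
there is one of $\varphi(b),\varphi(c),\varphi(d)$. Hence $w1^\omega$ is
singular for $\varphi(d)$. Since $\varphi(d)\at{1^{3n}}=\varphi(d)$, so
are the distinct rays $1^{3nj}w1^\omega$ for all $j\ge0$.
\end{proof}

\end{document}
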